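\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{THM}{Theorem}
\newtheorem{LMA}[THM]{Lemma}
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{CORO}[THM]{Corollary}
\newtheorem{CONJ}[THM]{Conjecture}
\newtheorem{EG}[THM]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\drop}{\setminus}
\newcommand{\none}{\varnothing}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\hF}{\widehat{F}}
\newcommand{\hL}{\widehat{L}}

\begin{document}

\title[The integral tropical Hodge conjecture]{Tangential flows and the\\
integral tropical Hodge conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{lattice of integer flows, matroid, tropical cycle, Hodge conjecture}
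\subjclass{14T10, 05B35, 52C07, 14C30}


\begin{abstract}
A graph lies in the torus of its lattice of integer flows as a vector-valued
flow whose value on each edge is parallel to that edge.  Tropical cycles are the
flows of any dimension with this property, and the tropical Hodge conjecture
predicts which homology classes they carry.  It is known for divisors, and with
rational coefficients for rationally triangulable varieties.  We prove it, with
integer coefficients and in every dimension, for all tropical tori and all smooth
projective tropical varieties.  Consequently, Kontsevich's proposal to disprove
the classical Hodge conjecture by means of tropical abelian varieties cannot
succeed.
\end{abstract}

\maketitle

\section{Introduction.}

Let $G$ be a finite connected graph whose edges are oriented and have positive
lengths $\ell_e$.  Its \emph{lattice of integer flows} $\Lambda(G)$ carries the
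inner product $\sum_e\ell_e\beta(e)\gamma(e)$; see \cite{BHN}.  Fix a basis
$\beta_1,\ldots,\beta_g$ with Gram matrix $Q$, and put
$u_e=(\beta_1(e),\ldots,\beta_g(e))\in\ZZ^g$.  Drawing each edge $e$ as a segment
with displacement $\ell_eu_e$ maps $G$ into the torus $\RR^g/Q\ZZ^g$.  The
assignment $e\mapsto u_e$ is a flow with values in $\ZZ^g$, and it is
\emph{tangential}:\ its value on an edge is parallel to the edge.  Su and Wagner
\cite{SW} show that, for unit lengths, the lattice determines the matroid of $G$
apart from its co-loops, and they prove the same for every regular matroid.
Caporaso and Viviani \cite{CV} obtain the corresponding result for metric graphs.
These are uniqueness theorems for tangential flows.

The matching question of existence makes sense in every dimension.  Let
$\Lambda\subset\RR^n$ be any lattice of full rank, and call $X=\RR^n/\Lambda$ a
\emph{tropical torus}.  A \emph{tropical $p$-cycle} in $X$ is a polyhedral
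$p$-cycle with coefficients in $\ext^p\ZZ^n$ in which the coefficient of each
cell is an integer multiple of the primitive $p$-vector tangent to that cell.
It has a class in
$$
H_{p,p}(X)=H_p(X;\ext^p\ZZ^n)=\ext^p\Lambda\otimes\ext^p\ZZ^n .
$$
Which classes arise?  Mikhalkin and Zharkov \cite{MZ} give a necessary condition:\
the class must be annihilated by the \emph{eigenwave}
\begin{equation}\label{wave-torus}
\nu(\lambda_1\wedge\cdots\wedge\lambda_p\otimes\beta)=
\sum_{j=1}^p(-1)^j\,
\lambda_1\wedge\cdots\widehat{\lambda_j}\cdots\wedge\lambda_p
\otimes(\lambda_j\wedge\beta),
\end{equation}
which takes values in $\ext^{p-1}\Lambda\otimes\ext^{p+1}\RR^n$.  All of this
extends to smooth tropical varieties, which are polyhedral spaces modelled
locally on matroids.  (Section 2 has the definitions.)  The \emph{tropical Hodge
conjecture} asserts that, with rational coefficients, the necessary condition is
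also sufficient.

Kontsevich suggested that this might fail for tropical abelian varieties, and
that such a failure could be used to disprove the classical Hodge conjecture.
Zharkov \cite{Zh} explains the proposal and examines it for Weil classes in
dimension four.  In the positive direction, Jell, Rau, and Shaw \cite{JRS} settle
the case of codimension one, with integer coefficients.  Amini and Piquerez
\cite{AP2} state the conjecture for smooth projective tropical varieties, and
prove it with rational coefficients for those that are rationally triangulable.
For a torus, rational triangulability amounts to $\Lambda\subset\QQ^n$, and this
excludes the generic lattices that Kontsevich's proposal concerns.

We remove the restrictions on the variety and on the coefficients together.

\begin{THM}\label{main}
Let $X$ be a tropical torus or a smooth projective tropical variety, and let
$\alpha\in H_{p,p}(X)$ be an integral homology class.  Then $\alpha$ is the class
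of a tropical $p$-cycle with integer weights if and only if $\nu(\alpha)=0$.
\end{THM}

To our knowledge, both the rational statement for general $X$ and the integral
statement for rationally triangulable $X$ are new.  The classical integral Hodge
conjecture is false even for abelian varieties, as Engel, de~Gaay~Fortman, and
Schreieder \cite{EGS} show by an argument about regular matroids and lattices of
flows.  Their obstruction depends on the nonnegativity of certain edge lengths,
and they remark that it is lost without this.  The first case of Theorem
\ref{main} shows that nothing at all survives when signs are unrestricted.

\begin{CORO}\label{summand}
Let $Q$ be any positive definite real $g$-by-$g$ matrix.  There is a graph $G$,
with nonzero real edge lengths of either sign, such that $\Lambda(G)$ has an
orthogonal direct summand with Gram matrix $Q$.
\end{CORO}
\begin{proof}
In $X=\RR^g/Q\ZZ^g$ consider $\theta=\sum_k Qe_k\otimes e_k$.  Since $Q$ is
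symmetric, $\nu(\theta)=0$, so $\theta$ is the class of a tropical $1$-cycle.  Let
$G$ be its underlying graph.  Say that the edge $e$ has displacement $t_eu_e$ and
coefficient $m_eu_e$, with $u_e\in\ZZ^g$ primitive and $m_e\neq0$, and give it
length $t_e/m_e$.  For $x\in\ZZ^g$ the function $j(x):e\mapsto m_e(x\cdot u_e)$ is
a flow.  For $\gamma\in\Lambda(G)$ define $h(\gamma)\in\ZZ^g$ by
$Qh(\gamma)=\sum_e\gamma(e)t_eu_e$.  Then $\la j(x),\gamma\ra=x\cdot Qh(\gamma)$,
and $h\circ j$ is the identity because the class of the cycle is $\theta$.  Hence
$\Lambda(G)$ is the orthogonal direct sum of $j(\ZZ^g)$ and $\ker(h)$, and the
first summand has Gram matrix $Q$.
\end{proof}

The difficulty with an irrational $X$ is that it need not have any triangulation
with rational slopes.  We therefore treat the irrational numbers that define $X$
as variables.  This places $X$ in a family whose total space is a rational fan,
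and the fan does have a unimodular triangulation.  Two things then have to be
shown.  One is that, on a unimodular fan which is locally matroidal, every cycle
of the appropriate degree is homologous over $\ZZ$ to a tangential one; this comes
from filtering chains by their distance from being tangential.  The other is that
a class in the kernel of $\nu$ extends from $X$ to the total space.  The eigenwave
turns out to be the first obstruction to extending it, and the higher
obstructions vanish.  Slicing the tangential cycle then gives the cycle we want
in $X$.

Section 2 fixes the definitions and states the two results from the literature
on which we depend.  Section 3 treats tangential chains on fans.  Section 4
constructs the family and proves Theorem \ref{main}.  Section 5 contains some
extensions, examples, and a conjecture.

\section{Preliminaries.}

\subsection{Tropical varieties.}

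A polyhedron $\sigma\subseteq\RR^n$ has \emph{rational slopes} if it is defined by
finitely many inequalities $a\cdot x\geq b$ with $a\in\ZZ^n$ and $b\in\RR$.  Let
$L_\sigma$ be the lattice of integer vectors parallel to $\sigma$, and let
$\rec(\sigma)$ be its recession cone.  A fan is \emph{unimodular} if each of its
cones is generated by part of a basis of the ambient lattice.

Let $Y$ be a locally finite polyhedral complex of pure dimension $d$ in $\RR^n$,
in which every cell has rational slopes and has a vertex.  We consider two
situations.

\smallskip\noindent
(E)\ The complex $Y$ is finite, and the recession cones of its cells form a
unimodular fan $\Delta$.  We put $\Lambda=0$.

\smallskip\noindent
(P)\ The cells of $Y$ are bounded, and they form finitely many orbits under a
discrete group $\Lambda$ of translations preserving $Y$.  We put $\Delta=\{0\}$.

\smallskip\noindent
Let $\overline{Y}$ be the closure of $Y$ in the tropical toric variety of
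$\Delta$, and let $X=\overline{Y}/\Lambda$.  This space is compact.  The cells of
$\overline{Y}$ are indexed by a cell $\sigma$ of $Y$ and a face $\eta$ of
$\rec(\sigma)$:\ the cell $\sigma/\eta$ is the image of $\sigma$ in the stratum
$\RR^n/\mathrm{span}(\eta)$.  Its faces are obtained by shrinking $\sigma$ or
enlarging $\eta$.  We identify $\sigma/0$ with $\sigma$.  Subdivisions of $Y$ are
always assumed to satisfy (E) or (P) with the same $\Delta$ and $\Lambda$.

The \emph{Bergman fan} of a loopless matroid on a set $E$ lies in
$\RR^E/\RR(1,\ldots,1)$.  It has one cone for each chain of proper nonempty flats,
spanned by their indicator vectors.  Call a union of rational cones
\emph{matroidal} if it is carried onto the support of a Bergman fan by an
isomorphism between the lattices of integer points of the two linear spans.
Adding a co-loop multiplies the support by $\RR$.  We say that $X$ is
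\emph{smooth} if the local cone of $Y$ at each point is matroidal.

A smooth $X$ is \emph{projective} if (E) holds and $\Delta$ is a subfan of a
complete projective unimodular fan.  A tropical torus is the case of (P) in which
$Y$ covers $\RR^n$.

\subsection{Homology and cycles.}

Tropical homology \cite{IKMZ} uses the coefficient groups
\begin{equation}\label{coeff}
F_p(\sigma/\eta)=\sum_{\sigma'\supseteq\sigma}\ext^p(L_{\sigma'}/L_\eta)
\ \subseteq\ \ext^p(\ZZ^n/L_\eta).
\end{equation}
If $c'$ is a face of $c$ then inclusion and projection give a map
$F_p(c)\to F_p(c')$, which we suppress from the notation.  Let $C_q(X;F_p)$ be the
group of $\Lambda$-invariant formal sums $\sum\beta_c\,c$ over oriented $q$-cells
of $\overline{Y}$, with $\beta_c\in F_p(c)$.  The boundary is
$\partial(\beta c)=\sum_{c'}[c:c']\,\beta\,c'$, in which $[c:c']$ is the incidence
sign, and the homology is denoted by $H_{p,q}(X)$.  Subdivision induces an
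isomorphism on these groups; see \cite{JRS,MZ}.  Let $F^p$ be the sheaf on $X$
whose stalk along $c$ is $\Hom(F_p(c),\QQ)$.  Then $H^{p,q}=H^q(X;F^p)$ is the
dual of $H_{p,q}(X)\otimes\QQ$.

For an oriented $p$-cell $\sigma$, let $\vol_\sigma$ be the positive generator of
$\ext^pL_\sigma$.  A \emph{tropical $p$-cycle} is a chain
$$
Z=\sum_\sigma m_\sigma\,\vol_\sigma\,\sigma,\qquad m_\sigma\in\ZZ,
$$
on the $p$-cells of some subdivision of $Y$, such that $\partial Z=0$.  This
equation is the usual balancing condition on the weights $m_\sigma$.

\subsection{The eigenwave.}

For each cell $c=\sigma/\eta$ choose a vertex $o_c$ of $\sigma$, compatibly with
the action of $\Lambda$.  The formula
\begin{equation}\label{wave}
\nu(\beta c)=\sum_{c'}[c:c']\,\big(\beta\wedge(o_c-o_{c'})\big)\,c'
\end{equation}
induces a map $\nu:H_{p,q}(X)\to H_{p+1,q-1}(X)\otimes\RR$ that depends neither on
the choices nor on the subdivision.  Up to sign this is the eigenwave of
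\cite{MZ}, whose dual is the monodromy operator of \cite{AP1,AP2}.  On a torus it
is given, up to sign, by (\ref{wave-torus}).

\begin{LMA}[Mikhalkin and Zharkov]\label{necessary}
If $Z$ is a tropical cycle then $\nu(Z)=0$.
\end{LMA}
\begin{proof}
For every facet $c'$ of $c=\sigma$, the vector $o_c-o_{c'}$ is parallel to
$\sigma$.  Its exterior product with $\vol_\sigma$ is therefore zero.
\end{proof}

\subsection{Duality and hard Lefschetz.}

For a finite rational fan $\Phi$, define $F_i(\xi)$ for $\xi\in\Phi$ by
(\ref{coeff}) with $\eta=0$.  Let $K(\Phi,i)$ be the cellular complex that has
$\bigoplus_{\dim\xi=q}F_i(\xi)$ in degree $q$.  It computes the tropical
Borel--Moore homology of the support $|\Phi|$.  Call $\Phi$ \emph{stably
matroidal} if $|\Phi|\times\RR^m$ is matroidal for some $m\geq0$.

\begin{LMA}\label{duality}
If $\Phi$ is stably matroidal then, for every $i$, the homology of $K(\Phi,i)$
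vanishes in all degrees less than $\dim\Phi$.
\end{LMA}
\begin{proof}
Jell, Rau, and Shaw \cite{JRS} prove Poincar\'e duality over $\ZZ$ for tropical
manifolds.  For a matroidal fan of dimension $\delta$, it identifies the
Borel--Moore homology in degree $q$ with integral tropical cohomology in degree
$\delta-q$.  The latter vanishes for $q<\delta$, since the fan contracts
conically to its apex.  This applies to $|\Phi|\times\RR^m$.  Computed with the
cells $\xi\times\RR^m$, the complex for this product is
$\bigoplus_aK(\Phi,i-a)\otimes\ext^a\ZZ^m$ with degrees raised by $m$.  It has
$K(\Phi,i)$ as a summand.
\end{proof}

A \emph{Lefschetz class} on $X$ is an element $\omega\in H^{1,1}$ such that:\\
(i)\ $\omega$ vanishes on the image of $\nu:H_{0,2}(X)\to H_{1,1}(X)\otimes\RR$;\\
(ii)\ multiplication by $\omega^k$ is an isomorphism $H^{p,q}\to H^{p+k,q+k}$
whenever $k\geq0$ and $p+q=d-k$.

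\begin{THM}[Amini and Piquerez]\label{lefschetz}
Every smooth projective tropical variety has a Lefschetz class.
\end{THM}

One takes the class of an ample divisor on the ambient toric variety.  Property
(ii) is the hard Lefschetz theorem of \cite{AP1}; it is an open condition, so the
class may be taken rational.  Property (i) holds for the class of any divisor
\cite{JRS}.  Theorem \ref{lefschetz} is not used for tori.

\section{Tangential chains on unimodular fans.}

\subsection{A filtration.}

In this section $\Sigma$ is a unimodular fan, possibly with infinitely many
cones.  We identify a cone with its set of primitive ray generators, and we write
$e_\tau$ for the exterior product of the generators in $\tau$, in some order.
For $\pi\in\Sigma$, the \emph{star} $\Sigma^\pi$ is the unimodular fan formed by
the images of the cones $\xi\supseteq\pi$ modulo the span of $\pi$.  Some rays are
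designated as \emph{infinite}, and a set $\Sigma^\circ$ of cones is retained, in
one of two ways.

\smallskip\noindent
(A)\ The fan is finite, no ray is infinite, and $\Sigma^\circ=\Sigma$.

\smallskip\noindent
(B)\ The set $\Sigma^\circ$ consists of the cones having at least one ray that is
not infinite.  Each of these cones is contained in only finitely many others.

\smallskip
Given $\xi\in\Sigma^\circ$ and a set $\eta$ of infinite rays of $\xi$, let
$\xi/\eta$ be the cell with one coordinate for each $v\in\xi$, this coordinate
being equal to $\infty$ if $v\in\eta$ and ranging over $(0,\infty)$ otherwise.  Its
dimension is $|\xi\drop\eta|$.  Each $v\in\xi\drop\eta$ gives a facet
$(\xi-v)/\eta$ provided that $\xi-v\in\Sigma^\circ$, and a facet $\xi/(\eta+v)$
provided that $v$ is infinite.  Define $F_i(\xi/\eta)$ by (\ref{coeff}).  Let
$K=K(\Sigma,i)$ be the complex of all formal sums of these cells, finite or not,
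with coefficients in $F_i$.  In case (A) this agrees with Subsection 2.4.

Let $T(\Sigma,i)\subseteq K$ consist of the chains supported on cells with
$\eta=\none$ in which the coefficient of each $\xi$ lies in
$e_\xi\wedge F_{i-|\xi|}(\xi)$.  It is zero in degrees greater than $i$.  In
degree $i$ it consists of the tangential chains $\sum m_\xi e_\xi\,\xi$.

\begin{LMA}\label{filtration}
There is a finite filtration of $K$ by subcomplexes
$$
T(\Sigma,i)=K^0\subseteq K^1\subseteq K^2\subseteq\cdots
$$
such that, for $k\geq1$, the quotient $K^k/K^{k-1}$ is a direct product of
complexes $K_\pi$ indexed by the cones $\pi\in\Sigma$ with $k$ rays.  If $\pi$ has
an infinite ray then $K_\pi$ is contractible.  Otherwise $K_\pi$ is
$T(\Sigma^\pi,i)$, formed as in \textup{(A)}, with degrees raised by $k$.
\end{LMA}
\begin{proof}
Fix a cell $\xi/\eta$, and choose a complement to $L_\xi$ in the ambient lattice.
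This splits $L_{\xi'}$ for every $\xi'\supseteq\xi$ at once.  Since the rays of
$\xi$ form a basis of $L_\xi$, we obtain
\begin{equation}\label{split}
F_i(\xi/\eta)\ \cong\ \bigoplus_{\tau\subseteq\xi\drop\eta}
e_\tau\wedge F_{i-|\tau|}(\xi/\xi),
\end{equation}
where $F_j(\xi/\xi)$ is given by (\ref{coeff}) with $\eta=\xi$.  Give the summand
indexed by $\tau$ the \emph{label} $\pi=\xi\drop\tau$, and note that
$\eta\subseteq\pi$.  The sum of the summands with $|\pi|\leq k$ is spanned by the
products $e_\tau\wedge y$ with $|\xi\drop\tau|\leq k$ and
$y\in F_{i-|\tau|}(\xi/\eta)$, so it does not depend on the complement.  Let $K^k$
consist of the chains whose coefficients all lie in these subgroups.  Then
$K^0=T(\Sigma,i)$, and the decomposition by labels is canonical on each quotient
$K^k/K^{k-1}$.

Consider a coefficient $e_\tau\wedge y$ on $\xi/\eta$ with label $\pi$.  Its
boundary has terms of four kinds.\\
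(1)\ A ray $v\in\tau$ is deleted.  The coefficient becomes
$\pm e_{\tau-v}\wedge(v\wedge y)$, and the label is still $\pi$.\\
(2)\ A ray $v\in\pi\drop\eta$ is deleted.  The label becomes $\pi-v$.\\
(3)\ An infinite ray $v\in\tau$ is added to $\eta$.  The coefficient becomes
zero.\\
(4)\ An infinite ray $v\in\pi\drop\eta$ is added to $\eta$.  The label is still
$\pi$, and the image of $y$ in $F_{i-|\tau|}(\xi/\xi)$ is unchanged.

Thus each $K^k$ is a subcomplex.  Only terms of kinds (1) and (4) survive in
$K^k/K^{k-1}$, and they preserve the label, so the quotient is a product of
complexes $K_\pi$.  The terms of $K_\pi$ are indexed by independent choices of a
set $\tau$ disjoint from $\pi$ with $\pi\cup\tau\in\Sigma^\circ$, and of a set
$\eta$ of infinite rays of $\pi$.  The coefficient group does not depend on
$\eta$.

If $\pi$ has an infinite ray $v$, then the terms of kind (4) for $v$ exhibit
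$K_\pi$ as the mapping cone of an identity map, up to signs, so it is
contractible.  If not, then $\eta=\none$ and $\pi\in\Sigma^\circ$, so that $\tau$
ranges over all cones of $\Sigma^\pi$.  The term for $\tau$ is
$F_{i-|\tau|}((\pi\cup\tau)/(\pi\cup\tau))$, in degree $k+|\tau|$, and the
differential is given by (1).  This is the stated shift of $T(\Sigma^\pi,i)$.
\end{proof}

\subsection{The local complex.}

Lemma \ref{local} is in substance a known vanishing theorem for the homology of
compactified matroidal fans; compare Amini and Piquerez \cite{AP3}.  We need it
over $\ZZ$ and in the form below, and the filtration gives a short proof.

\begin{LMA}\label{local}
Let $\Phi$ be a finite unimodular fan all of whose stars, including $\Phi$
itself, are stably matroidal.  Then $T(\Phi,i)$ has no homology outside degree
$i$.
\end{LMA}
\begin{proof}
We use induction on $\delta=\dim\Phi$.  The complex is zero in degrees above $i$.
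If $i>\delta$ then $F_i=0$ and there is nothing to prove, so assume that
$i\leq\delta$.  Apply Lemma \ref{filtration} in case (A).  By induction, for
$\pi\neq\none$ the complex $K_\pi$ has homology only in degree $i+|\pi|>i$.  Hence
$K/K^0$ has no homology in degrees at most $i$, and so $H_j(K^0)\cong H_j(K)$ for
$j<i$.  Since $j<i\leq\delta$, this group vanishes by Lemma \ref{duality}.
\end{proof}

\subsection{Making a cycle tangential.}

\begin{PROP}\label{straighten}
In case \textup{(B)}, assume that $\Sigma^\pi$ is stably matroidal for every
$\pi\in\Sigma^\circ$.  Let $\Lambda$ be a group of lattice automorphisms that
preserves $\Sigma$ and $\Sigma^\circ$ and acts freely on the nonzero cones.  Then
every $\Lambda$-invariant cycle of degree $i$ in $K(\Sigma,i)$ differs by the
boundary of an invariant chain from a cycle of the form
$$
\sum_{\xi\in\Sigma^\circ,\ |\xi|=i}m_\xi\,e_\xi\,\xi,\qquad m_\xi\in\ZZ.
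$$
\end{PROP}
\begin{proof}
Since the action is free, the filtration of Lemma \ref{filtration} induces one on
invariant chains whose $k$-th quotient is the product of one $K_\pi$ for each
orbit of cones with $k$ rays.  For $k\geq1$ each factor is either contractible
or, by Lemma \ref{local}, has homology only in degree $i+k$.  The quotient of the
invariant part of $K$ by that of $K^0$ therefore has no homology in degree $i$.
So every invariant cycle of degree $i$ is homologous to one in $K^0$.
\end{proof}

\section{A family of varieties, and proof of Theorem 1.}

Throughout this section $X=\overline{Y}/\Lambda$ is smooth, of type (E) or (P).

\subsection{The family.}

Choose real numbers $w_1,\ldots,w_r$ with $r\geq1$, linearly independent over
$\QQ$, such that every vertex of $Y$ and every element of $\Lambda$ has the form
$$
x=w_1x_1+\cdots+w_rx_r,\qquad x_1,\ldots,x_r\in\ZZ^n.
$$
This is possible because there are finitely many orbits of vertices.  We may
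replace $w=(w_1,\ldots,w_r)$ by $w/m$ for any positive integer $m$.  For
$t\in\RR^r$ put $x(t)=\sum_at_ax_a$, so that $x(w)=x$.  For a cell $\sigma$ of $Y$,
let $\sigma(t)$ be the sum of $\rec(\sigma)$ and the convex hull of the points
$v(t)$, as $v$ ranges over the vertices of $\sigma$.

\begin{LMA}\label{family}
There is an open convex cone $C\subset\RR^r\drop\{0\}$ containing $w$ such that,
for all $t\in C$, the following hold.  Each $\sigma(t)$ has the same normal fan as
$\sigma$; the map $\sigma\mapsto\sigma(t)$ is an isomorphism of polyhedral
complexes; and the map $\lambda\mapsto\lambda(t)$ takes $\Lambda$ isomorphically
to a discrete group.
\end{LMA}
\begin{proof}
For $a\in\ZZ^n$ and vertices $v,v'$, the expression $a\cdot(v(t)-v'(t))$ is a
rational linear form in $t$.  If it vanishes at $w$ then it vanishes identically,
and otherwise it keeps its sign near $w$.  Let $v,v'$ range over the vertices of
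$\sigma$, and $a$ over generators of the cones of its normal fan.  This shows
that the normal fan is constant near $w$.

If two cells meet in a face $\tau$, then some $a\in\ZZ^n$ is minimized on the first
cell exactly along $\tau$ and maximized on the second exactly along $\tau$.  If
they are disjoint, then the minimum of some $a\in\ZZ^n$ on the first exceeds its
maximum on the second.  Both conditions persist near $w$.  A basis of $\Lambda$
stays linearly independent near $w$, so in case (P) cells that are far apart
remain disjoint.  Only finitely many orbits of pairs of cells are left to
consider.  Finally, all the conditions are invariant under scaling $t$.
\end{proof}

The cells of the total space are
$\widehat\sigma=\{(x,t):\ t\in C,\ x\in\sigma(t)\}$.  The group $\Lambda$ acts on
them through the lattice automorphisms $(x,t)\mapsto(x+\lambda(t),t)$ of
$\ZZ^{n+r}$.  If $v$ is a vertex of $\sigma$ and $s_v(t)=(v(t),t)$, then the lattice
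of integer vectors parallel to $\widehat\sigma$ is
$\hL_\sigma=L_\sigma\oplus s_v(\ZZ^r)$.  Define
\begin{equation}\label{hat}
\hF_i(\sigma/\eta)=\sum_{\sigma'\supseteq\sigma}\ext^i(\hL_{\sigma'}/L_\eta)
=\bigoplus_jF_j(\sigma/\eta)\wedge\ext^{i-j}s_v(\ZZ^r).
\end{equation}
These groups form a coefficient system on the cells of $\overline{Y}$, and
$C_\bullet(X;\hF_i)$ denotes the complex of $\Lambda$-invariant chains.  For
$J\subseteq[r]=\{1,\ldots,r\}$ let $\varepsilon_J\in\ext^{|J|}\ZZ^r$ be the product
of the corresponding coordinate vectors.  Contraction with the coordinate
functions $t_1,\ldots,t_r$ gives a surjection
$$
\kappa:\hF_{p+r}\to F_p.
$$
It sends $\beta\wedge s_v(\varepsilon_{[r]})$ to $\beta$ and kills the other
summands of (\ref{hat}).  It does not depend on $v$, and it induces a chain map.

\subsection{Extending a class.}

Filter $\hF_i$ by the subgroups $F_j\wedge\hF_{i-j}$.  By (\ref{hat}), the
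successive quotients are $F_j\otimes\ext^{i-j}\ZZ^r$.  After tensoring with $\QQ$
and summing over $i$, this gives a spectral sequence converging to the homology
of $C_\bullet(X;\hF_\bullet)\otimes\QQ$, with
$$
E^1=\bigoplus_{j,q,k}H_{j,q}(X)\otimes\ext^k\QQ^r .
$$
The differential $d^s$ changes $(j,q,k)$ to $(j+s,\,q-1,\,k-s)$.

Write $o_c-o_{c'}=\sum_aw_a(o_c-o_{c'})_a$ in (\ref{wave}), so that
$\nu=\sum_aw_a\nu_a$ with each $\nu_a$ defined over $\ZZ$.  Since the $w_a$ are
independent over $\QQ$, a rational class is killed by $\nu$ if and only if it is
killed, rationally, by every $\nu_a$.

\begin{LMA}\label{first}
The first differential is
$d^1(\alpha\otimes\varepsilon_J)=\sum_{a\in J}\pm\,\nu_a(\alpha)\otimes
\varepsilon_{J-a}$.
\end{LMA}
\begin{proof}
Let $\sum\beta_c\,c$ represent $\alpha$, and lift it to the invariant chain
$\sum(\beta_c\wedge s_{o_c}(\varepsilon_J))\,c$.  For a facet $c'$ of $c$, the maps
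$s_{o_c}$ and $s_{o_{c'}}$ differ on the $a$-th coordinate vector by
$(o_c-o_{c'})_a$.  Expand the boundary of the lift in terms of the $s_{o_{c'}}$.
The terms that contain none of these differences sum to zero, since we began with
a cycle.  The terms that contain exactly one give the stated formula.
\end{proof}

In the next proof, the argument for (c) is Deligne's degeneration criterion
\cite{De}, and the argument for (b) is the usual one for abelian schemes, by
multiplication by an integer.

\begin{LMA}\label{degenerate}
We have $d^s=0$ for all $s\geq2$ in each of the following cases:\\
\textup{(a)}\ $r=1$;\\
\textup{(b)}\ $X$ is a tropical torus;\\
\textup{(c)}\ $X$ has a Lefschetz class.
\end{LMA}
\begin{proof}
Case (a) is clear, since $k\leq r$.  For the others we pass to the dual spectral
sequence.  Let $\hF^i$ be the sheaf on $X$ whose stalk along $c$ is
$\Hom(\hF_i(c),\QQ)$.  Its sections are constant exterior forms in $(x,t)$, taken
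modulo those that vanish on the adjacent cells $\widehat\sigma$.  So
$\bigoplus_i\hF^i$ is a sheaf of algebras, and the dual filtration is by powers of
the ideal generated by $dt_1,\ldots,dt_r$.  The first page is
$$
E_1=\bigoplus_{j,q,k}H^{j,q}\otimes\ext^k(\QQ^r)^* .
$$
Call $j+q$ the \emph{level}.  Then $d_s$ lowers the level by $s-1$.

In case (b), the map $(x,t)\mapsto(2x,t)$ covers multiplication by $2$ on $X$ and
preserves the filtration, so it acts on the spectral sequence.  On
$H^{j,q}=\ext^q\Lambda^*\otimes\ext^j(\QQ^n)^*$ it is multiplication by $2^{j+q}$,
and it fixes each $dt_a$.  Since $d_s$ commutes with this action, it vanishes
unless it preserves the level.

In case (c), let $\omega$ be a Lefschetz class.  The obstruction to lifting it
through
$$
0\to(\QQ^r)^*\to\hF^1\to F^1\to0
$$
is $d_1\omega$.  This vanishes by property (i) and Lemma \ref{first}.  Cup product
with a cocycle representing a lift is a filtered map of cochain complexes.  It
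induces an operator $\mathsf{L}$ on every page, which commutes with the
differentials and is multiplication by $\omega$ on $E_1$.  By property (ii),
$\mathsf{L}^h$ is an isomorphism from level $d-h$ to level $d+h$ of $E_1$, for
every $h\geq0$.  Since $d_1$ preserves levels, the same is true of $E_2$.

Let $s\geq2$, and assume inductively that $E_s=E_2$.  This page is spanned by the
images under powers of $\mathsf{L}$ of the \emph{primitive} elements, which are
those $y$ of some level $d-h$, with $h\geq0$, such that $\mathsf{L}^{h+1}y=0$.  For
such a $y$, the element $d_sy$ has level $d-(h+s-1)$, and $\mathsf{L}^{h+s-1}$ is
injective on that level.  But $h+s-1\geq h+1$, so that
$$
\mathsf{L}^{h+s-1}d_sy=\pm\,d_s\mathsf{L}^{h+s-1}y=0 .
$$
Hence $d_sy=0$, and it follows that $d_s=0$.
\end{proof}

Lemma \ref{degenerate} is a rational statement.  The freedom to divide $w$ by an
integer turns it into an integral one.

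\begin{PROP}\label{lift}
Assume that one of the cases of Lemma \ref{degenerate} holds.  Let
$z\in C_p(X;F_p)$ be a cycle whose class is killed by $\nu$.  After replacing $w$
by $w/m$ for a suitable $m$, there is a cycle $\widehat z\in C_p(X;\hF_{p+r})$ with
integer coefficients such that $\kappa(\widehat z)=z$.
\end{PROP}
\begin{proof}
The map $\kappa$ is the projection of $\hF_{p+r}$ onto the top quotient of its
filtration.  By Lemmas \ref{first} and \ref{degenerate}, the element
$[z]\otimes\varepsilon_{[r]}$ of $E^1$ is killed by all the differentials.  So
there is a rational cycle $y$ such that $\kappa(y)-z$ is a rational boundary.
Since $\kappa$ is surjective on chains, we may alter $y$ by a boundary so that
$\kappa(y)=z$.

Write the coefficient of each cell $c$ in $y$ as
$\sum_J\beta_{c,J}\wedge s_{o_c}(\varepsilon_J)$.  Then $\beta_{c,[r]}$ is the
coefficient of $c$ in $z$, so it is integral.  There are finitely many orbits of
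cells, so some integer $m$ clears the denominators of all the $\beta_{c,J}$.
Replacing $w$ by $w/m$ amounts to using $t/m$ as the coordinate on $\RR^r$.  The
new coordinate vectors are $m$ times the old ones, so that
$\varepsilon'_J=m^{|J|}\varepsilon_J$.  The coefficient of $c$ in
$\widehat z=m^ry$ is
$$
\sum_Jm^{r-|J|}\beta_{c,J}\wedge s_{o_c}(\varepsilon'_J).
$$
This is integral for the new lattice, and the new contraction sends it to
$\beta_{c,[r]}$.
\end{proof}

\subsection{Triangulating the total space.}

Shrink $C$ so that it is the cone over an open box with rational corners in a
rational affine hyperplane.  Subdivide each side of the box at a sequence of
rational points that accumulates only at its two ends.  This divides $C$ into
rational polyhedral cones, locally finitely.  For each such cone $\gamma$ and each
cell $\sigma$ of $Y$, let $\sigma_\gamma$ be the closure of the part of
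$\widehat\sigma$ lying over $\gamma$.  It is a pointed rational cone, whose
intersection with $\RR^n\times\{0\}$ is $\rec(\sigma)$.  By Lemma \ref{family}, the
cones $\sigma_\gamma$ and the cones of $\Delta$ together form a $\Lambda$-invariant
fan.

Every finite fan has a unimodular subdivision that retains all of its unimodular
cones \cite[Theorem 11.1.9]{CLS}.  Hence a unimodular subdivision of the boundary
of a cone extends over the cone:\ join it to an interior rational ray, and apply
that theorem.  Doing this by induction on dimension, for one cone in each
$\Lambda$-orbit, produces a $\Lambda$-invariant unimodular subdivision $\Sigma$
that contains $\Delta$.  Designate the rays of $\Delta$ as the infinite ones.  Then
$\Sigma^\circ$ is the set of cones that meet $\RR^n\times C$, and we are in case (B)
of Section 3.

\begin{LMA}\label{hypotheses}
The fan $\Sigma$ and the group $\Lambda$ satisfy the hypotheses of Proposition
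\ref{straighten}.  If the relative interior of $\xi\in\Sigma^\circ$ lies in that of
$\widehat\sigma$, then $F_i(\xi/\eta)=\hF_i(\sigma/\eta)$.
\end{LMA}
\begin{proof}
Let $v$ be a vertex of $\sigma$.  The lattice automorphism
$(x,t)\mapsto(x-v(t),t)$ identifies the local cone of the total space along
$\widehat\sigma$ with the product of $\RR^r$ and the local cone of $Y$ along
$\sigma$.  This is matroidal.  The same local cone is isomorphic to
$|\Sigma^\xi|\times\RR^{|\xi|}$, so $\Sigma^\xi$ is stably matroidal.  The maximal
cones containing $\xi$ have the lattices $\hL_{\sigma'}$ of the maximal cells
$\sigma'\supseteq\sigma$, and all of these occur.  This gives the equality of
coefficient groups.

Finally, if $\Lambda\neq0$ then every nonzero cone is in $\Sigma^\circ$.  If
$\lambda$ preserves such a cone then it fixes the sum $(x,t)$ of its generators.
Then $\lambda(t)=0$ with $t\in C$, and so $\lambda=0$.
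\end{proof}

\begin{PROP}\label{slice}
For every cycle $\widehat z\in C_p(X;\hF_{p+r})$, the class of
$\kappa(\widehat z)$ in $H_{p,p}(X)$ is the class of a tropical $p$-cycle with
integer weights.
\end{PROP}
\begin{proof}
Let $K$ be the complex of $\Lambda$-invariant chains in $K(\Sigma,p+r)$.  We
construct one chain map into $K$ and another out of it.

A $q$-cell $\sigma/\eta$ of $\overline{Y}$ sweeps out a cell $\widehat\sigma/\eta$ of
dimension $q+r$, which we orient as the product of $\sigma/\eta$ with $C$.  Send it
to the sum of the cells $\xi/\eta$ of dimension $q+r$ into which it is subdivided,
with the same coefficient.  The subdivision is locally finite over $C$, the
interior facets cancel, and no cells lie over the boundary of $C$.  By Lemma
\ref{hypotheses} we obtain a chain map
$$
\mathsf{s}:C_q(X;\hF_{p+r})\to K_{q+r}.
$$

Next, suppose that a cone $\xi\in\Sigma$ meets the fibre $t=w$.  Its image in
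$\RR^r$ is a rational cone containing $w$, and $w$ lies in no rational hyperplane.
So this image has dimension $r$ and contains $w$ in its interior.  Thus $\xi$ meets
the fibre transversely, in a polyhedron $\xi_w$ of dimension $|\xi|-r$ with
rational slopes.  The recession cone of $\xi_w$ is spanned by the infinite rays of
$\xi$, and its faces are the slices of those faces of $\xi$ that meet the fibre.
Since $w$ lies in only one of the cones $\gamma$, the $\xi_w$ form finitely many
$\Lambda$-orbits.  They constitute a subdivision $Y'$ of $Y$; write $X'$ for $X$
with this cell structure.  Define
$$
\mathsf{r}:K_{q+r}\to C_q(X';F_p)
$$
by sending $\beta\cdot(\xi/\eta)$ to $\kappa(\beta)\cdot(\xi_w/\eta)$ if $\xi$ meets
the fibre, and to zero otherwise.  Orient the slices so that a slice followed by
$\RR^r$ has the orientation of the cell.  By transversality, $\mathsf{r}$ is a
chain map.  The composite $\mathsf{r}\circ\mathsf{s}$ is $\kappa$ followed by the
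subdivision map from $X$ to $X'$.

Now $\mathsf{s}(\widehat z)$ is a cycle of degree $p+r$ in $K$.  By Proposition
\ref{straighten} it is homologous to a cycle $\sum m_\xi e_\xi\,\xi$.  Hence
$\kappa(\widehat z)$ has the same class as the cycle
$$
Z=\sum_{\xi_w\neq\none}m_\xi\,\kappa(e_\xi)\,\xi_w .
$$
For each $\xi$ in this sum, the projection $L_\xi\to\ZZ^r$ has kernel $L_{\xi_w}$ of
rank $p$, and its image has some finite index $N_\xi$.  Extending a basis of the
kernel to a basis of $L_\xi$ shows that $\kappa(e_\xi)=\pm N_\xi\vol_{\xi_w}$.
Therefore $Z$ is a tropical $p$-cycle with integer weights.
\end{proof}

\subsection{Proof of Theorem 1.}

\begin{proof}[Proof of Theorem \ref{main}.]
The condition $\nu(\alpha)=0$ is necessary by Lemma \ref{necessary}.  Conversely,
assume that it holds, and represent $\alpha$ by a cycle $z\in C_p(X;F_p)$.  If $X$
is a torus then case (b) of Lemma \ref{degenerate} applies.  If $X$ is smooth and
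projective then case (c) applies, by Theorem \ref{lefschetz}.  Proposition
\ref{lift} gives a choice of $w$ and an integral cycle $\widehat z$ with
$\kappa(\widehat z)=z$.  Proposition \ref{slice}, for this $w$, shows that $\alpha$
is the class of a tropical $p$-cycle with integer weights.
\end{proof}

\section{Concluding observations.}

\subsection{Other varieties.}

The hypotheses of Theorem \ref{main} were used only through Lemma
\ref{degenerate}.  The same proof therefore gives the following.

\begin{CORO}
Let $X$ be smooth, of type \textup{(E)} or \textup{(P)}.  The conclusion of Theorem
\ref{main} holds if $X$ has a Lefschetz class.  It also holds, with no assumption
of projectivity, if the vertices of $Y$ are rational.
\end{CORO}

The eigenwave takes values in a real vector space, so it kills torsion.  Thus we
also obtain a statement that is invisible with rational coefficients.

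\begin{CORO}
On a smooth projective tropical variety, every torsion element of $H_{p,p}(X)$ is
the class of a tropical cycle.
\end{CORO}

\subsection{Some examples.}

\begin{EG}\label{weil}
Weil classes are carried by tropical cycles, in every dimension.
\emph{
Identify $\RR^{2m}$ with $\CC^m$ and $\ZZ^{2m}$ with $\ZZ[i]^m$, and let $I$ be the
resulting complex structure.  Let $A\in GL_m(\CC)$ have columns
$\lambda_1,\ldots,\lambda_m$, and let $\Lambda=A\,\ZZ[i]^m$.  The real and imaginary
parts of
$$
\bigwedge_{j=1}^m(\lambda_j-\sqrt{-1}\,I\lambda_j)\ \otimes\
\bigwedge_{j=1}^m(e_j-\sqrt{-1}\,Ie_j)
$$
are integral classes in $H_{m,m}(\RR^{2m}/\Lambda)$.  All $2m$ factors lie in one
eigenspace of $I$, which has dimension $m$.  So (\ref{wave-torus}) vanishes, and
Theorem \ref{main} applies.  For positive definite Hermitian $A$ these are
tropical Weil classes, of the kind considered in \cite{Zh} for $m=2$.  No
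polarization is needed here, and $A$ may be arbitrary.
}\end{EG}

\begin{EG}\label{minimal}
The minimal classes of a principally polarized tropical torus are carried by
tropical cycles.
\emph{
Let $X=\RR^g/Q\ZZ^g$ with $Q$ positive definite, and let
$$
\theta_p=\sum_{|S|=p}\Big(\bigwedge_{k\in S}Qe_k\Big)\otimes
\Big(\bigwedge_{k\in S}e_k\Big).
$$
In $\nu(\theta_p)$ the terms can be grouped so that each group has the factor
$\sum_kQe_k\wedge e_k$, which is zero because $Q$ is symmetric.  So every
$\theta_p$ is the class of a tropical cycle.  In contrast, on a very general
complex principally polarized abelian variety of dimension $g\geq4$, every
algebraic multiple of the minimal curve class is an even multiple \cite{EGS}.
Engel and Schreieder \cite{ES} show that it is in fact divisible by every prime up
to $g/2$.  In particular, Theorem \ref{main} should not be read as producing
classical algebraic cycles.
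}\end{EG}

\subsection{Tropical manifolds in general.}

Propositions \ref{straighten} and \ref{slice} need only the local matroidal
structure of $X$, whereas Lemma \ref{degenerate} is global.  For an abstract
compact tropical manifold, such as an integral affine manifold with nontrivial
linear holonomy, we see no reason for the higher differentials to vanish.  They
would be obstructions to the existence of cycles that the eigenwave does not
detect.  We have no example, but we expect that some hypothesis like that of
Theorem \ref{main} is needed.

\begin{CONJ}
There are a compact tropical manifold $X$ and a class $\alpha\in H_{p,p}(X)$ with
$\nu(\alpha)=0$, such that no nonzero multiple of $\alpha$ is the class of a
tropical cycle.
\end{CONJ}

By \cite{JRS}, such a class would have codimension at least two.

\begin{thebibliography}{ABC}

\bibitem{AP1}
O.~Amini and M.~Piquerez,
\emph{Hodge theory for tropical varieties},
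arXiv:2007.07826.

\bibitem{AP2}
O.~Amini and M.~Piquerez,
\emph{Tropical Clemens--Schmid sequence and existence of tropical cycles with a
given cohomology class},
arXiv:2012.13142.

\bibitem{AP3}
O.~Amini and M.~Piquerez,
\emph{Homology of tropical fans},
arXiv:2105.01504.

\bibitem{BHN}
R.~Bacher, P.~de~la~Harpe, and T.~Nagnibeda,
\emph{The lattice of integral flows and the lattice of integral cuts on a finite
graph},
Bull. Soc. Math. France \textbf{125} (1997), 167--198.

\bibitem{CV}
L.~Caporaso and F.~Viviani,
\emph{Torelli theorem for graphs and tropical curves},
Duke Math. J. \textbf{153} (2010), 129--171.

\bibitem{CLS}
D.A.~Cox, J.B.~Little, and H.K.~Schenck,
``Toric Varieties,''
Amer. Math. Soc., Providence, 2011.

\bibitem{De}
P.~Deligne,
\emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites
spectrales},
Publ. Math. IH\'ES \textbf{35} (1968), 107--126.

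\bibitem{EGS}
P.~Engel, O.~de~Gaay~Fortman, and S.~Schreieder,
\emph{Matroids and the integral Hodge conjecture for abelian varieties},
arXiv:2507.15704.

\bibitem{ES}
P.~Engel and S.~Schreieder,
\emph{On the degree of subvarieties on abelian varieties},
arXiv:2606.31894.

\bibitem{IKMZ}
I.~Itenberg, L.~Katzarkov, G.~Mikhalkin, and I.~Zharkov,
\emph{Tropical homology},
Math. Ann. \textbf{374} (2019), 963--1006.

\bibitem{JRS}
P.~Jell, J.~Rau, and K.~Shaw,
\emph{Lefschetz $(1,1)$-theorem in tropical geometry},
\'Epijournal G\'eom. Alg\'ebrique \textbf{2} (2018), Article 11.

\bibitem{MZ}
G.~Mikhalkin and I.~Zharkov,
\emph{Tropical eigenwave and intermediate Jacobians},
in ``Homological Mirror Symmetry and Tropical Geometry,''
Springer, 2014, 309--349.

\bibitem{SW}
Y.~Su and D.G.~Wagner,
\emph{The lattice of integer flows of a regular matroid},
J. Combin. Theory Ser. B \textbf{100} (2010), 691--703.

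\bibitem{Zh}
I.~Zharkov,
\emph{Tropical abelian varieties, Weil classes and the Hodge conjecture},
arXiv:2002.02347.

\end{thebibliography}
\end{document}
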